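\documentclass[a4paper,12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Birational topology of conjugate varieties]{Birational topology of simply connected conjugate varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every automorphism $\sigma$ of $\C$ which moves a totally real algebraic number, we construct a simply connected smooth projective threefold $X$ such that no birational model of $X$ has the same real cohomology algebra as a birational model of $X^\sigma$.
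Moreover, $X$ and $X^\sigma$ cannot be joined by any chain of stable bimeromorphic equivalences, deformations and homotopy equivalences of compact K\"ahler manifolds.
Serre's classical examples have the latter property because their fundamental groups differ.
We replace the fundamental group by a property of the rational cohomology algebra which turns out to be a stable bimeromorphic invariant.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective variety and let $\sigma\in\Aut(\C)$.
Base change along $\sigma$ yields the conjugate variety $X^\sigma$.
The two varieties have the same Hodge numbers, the same \'etale fundamental group and isomorphic cohomology algebras with $\ell$-adic or complex coefficients.

Serre \cite{serre} showed that their topological fundamental groups may nevertheless differ.
Since $\pi_1$ is both a topological and a birational invariant, his examples remain distinct however often one passes to another birational model or to a homeomorphic variety.

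Later examples are distinguished by cup products.
Charles \cite{charles} found conjugate varieties with non-isomorphic real cohomology algebras, and Schreieder answered a question of Reed \cite{reed} as follows.

\begin{theorem}[Schreieder {\cite[Theorem 6]{schreieder}}] \label{thm:schreieder}
In each dimension $\geq 4$, there is a pair of simply connected conjugate smooth projective varieties whose real cohomology algebras are not isomorphic.
\end{theorem}

Both proofs follow Voisin \cite{voisin:inv}: one blows up graphs of endomorphisms, and recovers the endomorphisms from the classes of the exceptional divisors.
Such arguments concern one particular model of the function field.
For recent examples among character varieties, see \cite{shen-zhang}.

In this paper we show that Serre's phenomenon occurs in its full birational strength for simply connected varieties.

\subsection{Real cohomology algebras of birational models}
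Our first result applies to all models at once.

\begin{theorem} \label{thm:real}
Let $L\subseteq\R$ be a finite Galois extension of $\Q$.
There is a simply connected smooth projective threefold $X$ with the following property.
If $\sigma,\tau\in\Aut(\C)$ differ on $L$, and if $Y_1$ and $Y_2$ are smooth projective varieties which are stably birational to $X^\sigma$ and $X^\tau$ respectively, then
\[
H^{2\ast}(Y_1,\R)\not\cong H^{2\ast}(Y_2,\R)
\]
as graded algebras.
\end{theorem}

The threefold $X$ is minimal and of general type.
Its products with projective spaces give examples in every dimension $\geq3$.
This bound is optimal, because simply connected conjugate surfaces are homeomorphic, see \cite[Section 6]{schreieder}.
The case of threefolds was left open there even for a single model.

\subsection{Chains of birational maps and homeomorphisms}
Theorem \ref{thm:real} does not exclude that a model of $X^\sigma$ is homeomorphic to a third variety, which in turn has a model homeomorphic to $X^\tau$.
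In order to exclude this, we have to control manifolds of which only the cohomology algebra is known.

We call two compact K\"ahler manifolds \emph{linked} if they are the ends of a finite sequence of compact K\"ahler manifolds in which any two neighbours
\begin{itemize}
\item are stably bimeromorphic, or
\item have isomorphic graded algebras $H^{2\ast}(-,\Q)$.
\end{itemize}
The second step includes deformations, homeomorphisms and homotopy equivalences.
The dimension and the fundamental group may change along the sequence.
The following is our main result.

\begin{theorem} \label{thm:main}
Let $L\subseteq\R$ be a finite Galois extension of $\Q$.
There is a simply connected smooth projective threefold $X$ such that $X^\sigma$ and $X^\tau$ are linked only if $\sigma|_L=\tau|_L$.
\end{theorem}

In particular, each automorphism of $\C$ which moves a totally real algebraic number takes some simply connected threefold to one that is not linked to it.
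We use the same $X$ in Theorems \ref{thm:real} and \ref{thm:main}.

\subsection{Applications to $K$-rational classes and to other fundamental groups}
For a subfield $K\subseteq\C$, let $H^{1,1}(Y,K)=H^{1,1}(Y)\cap H^2(Y,K)$, as in \cite{schreieder}.
These spaces usually vary under deformations.
In our examples, they remember the field $L$ along any chain.

\begin{theorem} \label{thm:field}
The threefold $X$ in Theorem \ref{thm:main} can be chosen such that the following holds for every compact K\"ahler manifold $Y$ which is linked to $X$.
If $H^{1,1}(Y,K)$ spans $H^{1,1}(Y)$, then $L\subseteq K$.
\end{theorem}

Our arguments also apply to products.
This gives a birational counterpart of \cite[Corollary 8]{schreieder}.

\begin{corollary} \label{cor:pi1}
For any smooth projective variety $Z$, there are two conjugate smooth projective varieties which both have fundamental group $\pi_1(Z)$ and which are not linked.
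\end{corollary}

\subsection{Constructions and methods of proof}
In Section \ref{sec:threefolds} we obtain $X$ from a complete intersection in an abelian variety with complex multiplication, by dividing out an automorphism of order three.
We use two different polarizations for the complete intersection.
This makes the subalgebra $R\subseteq H^{2\ast}(X,\Q)$ generated by the transcendental classes of degree two very rigid.

In Section \ref{sec:markings} we study embeddings of $R$ into the cohomology of an arbitrary compact K\"ahler manifold which satisfy one condition on annihilators.
We call them markings.
A marking produces a Hodge structure on $R^2$, and the Hodge--Riemann relations determine this Hodge structure almost completely.
In particular, it never contains Hodge classes.
It follows in Section \ref{sec:birational} that markings survive blowing up and blowing down.
The existence of a marking is therefore invariant under both steps of a chain.
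Since conjugation changes the CM type, the theorems follow in Sections \ref{sec:main} and \ref{sec:real}.

Several ideas come from earlier work.
Charles \cite{charles} discovered that real cohomology can detect a change of CM type through signs.
That subspaces defined by cup products are sub-Hodge structures is an observation of Deligne, used in \cite{voisin:inv}; see \cite{voisin:alg} for the resulting constraints on Hodge structures.
Voisin \cite{voisin:bir} controlled the cohomology of all bimeromorphic models of one manifold in her solution of the birational Kodaira problem.

\subsection{Conventions}
All manifolds are connected.
Two compact K\"ahler manifolds $Y_1$ and $Y_2$ are stably bimeromorphic if $Y_1\times\CP^a$ and $Y_2\times\CP^b$ are bimeromorphic for some $a,b\geq0$.
We write cup products as products and usually omit pullbacks from the notation.
Derivations are $\C$-linear and preserve degrees.
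For a $\Q$-vector space $V$, the group $\Aut(\C)$ acts on $V_\C=V\otimes\C$ through the second factor.

\section{Preliminaries}
\subsection{Blow-ups and Hodge--Riemann signs}
Let $Y$ be a compact K\"ahler manifold.
The next lemma follows from the blow-up formula, see \cite[Theorem 7.31]{voisin1}.

\begin{lemma} \label{lem:blow-up}
Let $Y'$ be the blow-up of $Y$ along a submanifold $C$ of codimension $\geq2$, and let $e$ be the class of the exceptional divisor.
Then $H^2(Y',\Q)=H^2(Y,\Q)\oplus\Q e$.
For $y\in H^2(Y,\C)$, $c\in\C$ and $\xi\in H^{k}(Y,\C)$, we have $(y+ce)\xi=0$ if and only if $y\xi=0$ and $c\cdot\xi|_C=0$.
\end{lemma}

Suppose that $\dim Y\geq2$.
We fix a K\"ahler class $\kappa$ and put $\ell(\xi)=\int_Y\xi\,\kappa^{\dim Y-2}$ for $\xi\in H^4(Y,\C)$.

\begin{lemma} \label{lem:signs}
If $s\neq0$ has type $(2,0)$ or $(0,2)$, then $\ell(s\overline s)>0$.
If $s$ has type $(1,1)$, $s^2=0$, and $s,\overline s$ are linearly independent, then $\ell(s\overline s)<0$.
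\end{lemma}

\begin{proof}
The first assertion is a Hodge--Riemann relation.
For the second, write $s=x+iy$ with $x,y$ real.
Then $x^2=y^2$ and $xy=0$.
By the Hodge index theorem, the form $\ell(z^2)$ is not positive semidefinite on the plane spanned by $x$ and $y$.
Hence $\ell(s\overline s)=2\ell(x^2)<0$.
\end{proof}

Multiplication by $(p-q)/2$ on $H^{p,q}(Y)$ defines a derivation $\delta_Y$ of $H^{2\ast}(Y,\C)$, the \emph{Hodge derivation}.
A rational or real subspace of $H^2$ is a sub-Hodge structure if and only if $\delta_Y$ preserves its complexification.

\subsection{Totally real fields with large Galois group}
We fix a finite Galois extension $L\subseteq\R$ of $\Q$ and an integer
\begin{equation} \label{eq:d}
d\geq 4[L:\Q]+4 ,
\end{equation}
and we put $\zeta=e^{2\pi i/3}$.
For an extension $F$ of $L$ of degree $d$, let $I=\Hom(F,\C)$.
The fibres of the restriction map $I\to\Hom(L,\C)$ are called \emph{blocks}.

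\begin{lemma} \label{lem:field}
There is a totally real extension $F$ of $L$ of degree $d$ such that every permutation of $I$ which preserves each block is induced by an automorphism of $\C$ which fixes $\zeta$.
\end{lemma}

\begin{proof}
Choose distinct primes $p_1,p_2,p_3>d$ which split completely in $L$, and a place $\mathfrak p_j$ of $L$ above each $p_j$.
By weak approximation, there is a monic polynomial over $L$ of degree $d$ with the following properties.
It has $d$ distinct real roots at every real place.
It is integral with separable reduction at all places above the $p_j$.
At $\mathfrak p_1$, $\mathfrak p_2$ and $\mathfrak p_3$, the irreducible factors of the reduction have degrees $(d)$, $(d-1,1)$ and $(2,1,\ldots,1)$ respectively, and at the other places above the $p_j$ they are linear.
Let $F$ be generated over $L$ by a root.

A Frobenius element at $p_j$ acts trivially on all blocks but one, and it has the prescribed cycle type on that block.
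By conjugating it, we can make this any given block.
A $d$-cycle, a $(d-1)$-cycle and a transposition generate the symmetric group, so all permutations in question occur.
Finally, complex conjugation acts trivially on $I$ and moves $\zeta$.
\end{proof}

From now on we fix such a field $F$.
We put $g=[F:\Q]\geq8$ and $E=F(\zeta)$.

\subsection{Hodge structures attached to sign functions} \label{subsec:T}
Let $V$ be a one-dimensional $E$-vector space, regarded as a $\Q$-vector space.
For $v\in I$, choose $0\neq\omega_v\in V_\C$ on which $F$ acts through $v$ and $\zeta\in E$ acts as the complex number $\zeta$.
The vectors $\omega_v$ and $\overline\omega_v$ form a basis of $V_\C$.
The invariants of $\mu_3=\langle\zeta\rangle$ in $\bigwedge^2V$ decompose as $T\oplus D$, where $D_\C$ is spanned by the classes $\omega_v\wedge\overline\omega_v$, and $T_\C$ has the basis
\[
s_{vw}:=\omega_v\wedge\overline\omega_w,\qquad v\neq w .
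\]
Note that $\overline{s}_{vw}=-s_{wv}$.
An automorphism $\rho$ of $\C$ takes the line $\C s_{vw}$ to $\C s_{\rho v,\rho w}$ if it fixes $\zeta$, and to $\C s_{\rho w,\rho v}$ otherwise.
It also preserves $D_\C$, so $T$ and $D$ are indeed rational.

A \emph{sign function} is a map $\eps:I\to\{\pm1\}$.
We write $T_\eps$ for the weight two Hodge structure on $T$ in which $s_{vw}$ has type
\[
(1+\lambda,1-\lambda),\qquad \lambda=(\eps_v-\eps_w)/2 .
\]
For a block $B$, let $k_B(\eps)$ be the smaller of the cardinalities of $B\cap\eps^{-1}(1)$ and $B\cap\eps^{-1}(-1)$.

Let $\mathfrak m_\eps\subseteq\R^I$ be the span of the functions $\eps\circ\rho$, where $\rho\in\Aut(\C)$ fixes $\zeta$ and preserves each block.
We let $f\in\mathfrak m_\eps$ act on $s_{vw}$ by the character $f(v)-f(w)$.
If $\delta$ denotes multiplication by $(p-q)/2$ on $T^{p,q}_\eps$, then $\frac12\,\eps\circ\rho$ acts as $\rho^{-1}\delta\rho$.

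\begin{lemma} \label{lem:T}
Suppose that $k_B(\eps)\geq3$ for all blocks $B$.
\begin{enumerate}
\item The characters of $\mathfrak m_\eps$ on the vectors $s_{vw}$ are nonzero and pairwise distinct.
\item Let $T'\subsetneq T_\eps$ be a rational sub-Hodge structure.
Then $T'$ has codimension at least $d$.
For any $v,w\in I$, there is a class $s_{ab}\notin T'_\C$ of type $(2,0)$ with $a,b\notin\{v,w\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1_a$ be the characteristic function of $a\in I$.
Since $\eps$ is non-constant on each block, Lemma \ref{lem:field} shows that $\mathfrak m_\eps$ contains $1_a-1_b$ whenever $a$ and $b$ lie in the same block.
A nonzero function supported on at most four elements is non-constant on some block, and so it is not orthogonal to $\mathfrak m_\eps$.
Applied to $1_v-1_w$ and to differences of two such functions, this gives (1).

The space $T'_\C$ is stable under $\delta$ and $\Aut(\C)$, hence under $\mathfrak m_\eps$.
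By (1), it is spanned by some of the $s_{ab}$.
Choose $s_{a'b'}\notin T'_\C$.
By Lemma \ref{lem:field}, we have $s_{ab}\notin T'_\C$ for all $a\neq b$ which lie in the blocks of $a'$ and $b'$ respectively.
There are at least $d$ such pairs.
Since $k_B(\eps)\geq3$, one of them avoids $v,w$ and satisfies $\eps_a=1$ and $\eps_b=-1$.
\end{proof}

\section{Some simply connected threefolds with complex multiplication} \label{sec:threefolds}
\subsection{The choice of a second polarization}
For $m\in\R^I_{>0}$, distinct elements $u,a,b\in I$ and $y\in\C^I$, we put
\[
\gamma_{uab}=\sum_{t\neq u,a,b}m_t\qquad\text{and}\qquad \Lambda_{ab}(y)=\sum_{u\neq a,b}\gamma_{uab}\,y_u .
\]
These will be intersection numbers on our threefolds.
Two subsets of $I$ with two elements each are called \emph{compatible} if they are equal or disjoint.
We need three properties of $m$.
\begin{enumerate}
\item[(A1)] Let $v\neq w$. If $\Lambda_{ab}(y)=0$ for all $\{a,b\}$ compatible with $\{v,w\}$, then $y=0$.
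\item[(A2)] If a sign function $\eta$ and a vector $y\in\R^I$ satisfy $\eta_a\eta_b\Lambda_{ab}(y)>0$ for all $a\neq b$, then $\eta$ is constant outside at most one element.
\item[(A3)] If a permutation $\pi$ of $I$ and positive numbers $r_{uv}=r_{vu}$ satisfy
$\gamma_{uvw}=r_{uv}r_{vw}r_{wu}\,\gamma_{\pi u,\pi v,\pi w}$
for all distinct $u,v,w$, then $\pi=\id$.
\end{enumerate}

\begin{lemma} \label{lem:m}
Properties (A1)--(A3) hold on a nonempty open subset of $\R^I_{>0}$.
\end{lemma}

\begin{proof}
Put $q_u=\frac13\sum_tm_t-m_u$.
This is an invertible linear change of coordinates, and $\gamma_{uab}=q_u+q_a+q_b$.
If $m$ is close to $(1,\ldots,1)$, then all $q_u$ are positive.

We first prove (A1) when the $q_u$ are positive and distinct.
With $S=\sum y_u$, $S'=\sum q_uy_u$ and $z_u=y_u-S/3$, we have
\begin{equation} \label{eq:Lambda}
\Lambda_{ab}(y)=S'-(2q_a+q_b)z_a-(q_a+2q_b)z_b .
\end{equation}
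Suppose that this vanishes for all $\{a,b\}$ compatible with $\{v,w\}$, and let $J=I\setminus\{v,w\}$.
For $a\in J$, the rational function
\[
\psi_a(x)=\frac{S'-(2q_a+x)z_a}{q_a+2x}
\]
takes the value $z_b$ at $q_b$ for all $b\in J\setminus\{a\}$.
Any two of these functions agree in at least three points, and so they coincide.
Their possible poles are distinct, so $\psi_a$ is constant, equal to its value $-z_a/2$ at infinity.
Thus $z_b=-z_a/2$ for all $a\neq b$ in $J$.
It follows that $z$ vanishes on $J$ and that $S'=0$.
The definitions of $S$ and $S'$ now give
\[
z_v+z_w=-\frac{g-3}{3}\,S\qquad\text{and}\qquad q_vz_v+q_wz_w=-\frac S3\sum_uq_u .
\]
Substituting into (\ref{eq:Lambda}), we find
\[
0=\Lambda_{vw}(y)=\frac S3\Bigl(\sum_uq_u+(g-3)(q_v+q_w)\Bigr).
\]
Hence $S=0$.
Since $q_v\neq q_w$, we get $z_v=z_w=0$ and so $y=0$.

Next we show that (A2) holds near $(1,\ldots,1)$.
Otherwise, normalizing $y$ and passing to a limit, we find $y\neq0$ and a function $\eta$ which takes each sign at least twice, such that $\eta_a\eta_b\Lambda_{ab}(y)\geq0$ for all $a\neq b$ at $m=(1,\ldots,1)$.
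At this point $\Lambda_{ab}(y)=(g-3)(x_a+x_b)$, where $x_a=S/2-y_a$.
For $a\neq a'$ in $\eta^{-1}(1)$ and $b\neq b'$ in $\eta^{-1}(-1)$, we obtain
\[
0\leq(x_a+x_{a'})+(x_b+x_{b'})=(x_a+x_b)+(x_{a'}+x_{b'})\leq0 .
\]
So the sum of any two coordinates of $x$ vanishes, and $x=0$.
As $\sum x_a=(g/2-1)S$, this gives the contradiction $y=0$.

For (A3), let $O=(a_0,a_1,b_0,b_1,c_0,c_1)$ consist of six distinct elements of $I$, and put
\[
\Omega_O(q)=\prod_{j,k,l\in\{0,1\}}(q_{a_j}+q_{b_k}+q_{c_l})^{(-1)^{j+k+l}} .
\]
The hypothesis of (A3) implies $\Omega_O(q)=\Omega_{\pi O}(q)$, because the factors $r_{uv}$ cancel in pairs.
If $\pi v\neq v$, we can choose $O$ to contain $v$ but not $\pi v$.
Then $\Omega_{\pi O}$ depends on the variable $q_{\pi v}$ and $\Omega_O$ does not.
Hence (A3) holds outside finitely many hypersurfaces.
\end{proof}

Since $F$ is dense in $\R^I$, we may fix $m\in F$ such that the numbers $m_v=v(m)$ are positive and satisfy (A1)--(A3).

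\subsection{Complete intersections modulo $\mu_3$}
Let $\eps$ be a sign function with $k_B(\eps)\geq4$ for all blocks $B$.
Let $A$ be a $g$-dimensional abelian variety with an action of $\mathcal O_E$, such that in $V=H^1(A,\Q)$ the class $\omega_v$ has type $(1,0)$ if $\eps_v=1$ and type $(0,1)$ if $\eps_v=-1$.
This prescribes a CM type of $E$, so $A$ exists.

The classes
\[
\theta_v=i\,\eps_v\,\omega_v\wedge\overline\omega_v
\]
are semipositive and form a basis of $D_\R$.
The K\"ahler classes in $D_\R$ are their positive linear combinations.
We choose an ample class $h\in D$ and rescale the $\omega_v$ so that $h=\sum\theta_v$.
The endomorphism $m$ of $V$ extends to a derivation $\partial_m$ of $\bigwedge V$, and
\[
h':=\tfrac12\,\partial_mh=\sum m_v\theta_v
\]
is a second rational ample class.
Let $\Sigma\subseteq A$ be the finite set of fixed points of $\mu_3$.

\begin{lemma} \label{lem:ci}
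There are $g-3$ very ample $\mu_3$-invariant divisors on $A$, one with class proportional to $h'$ and the others with class proportional to $h$, which satisfy the following.
Their successive intersections are smooth of the expected dimension, the resulting threefold $X_0$ contains $\Sigma$, and $\mu_3$ acts by scalars on the tangent spaces of $X_0$ along $\Sigma$.
\end{lemma}

\begin{proof}
For a line bundle $\mathcal H$, the bundle $(\mathcal H\otimes\zeta^\ast\mathcal H\otimes\zeta^{2\ast}\mathcal H)^{\otimes3}$ has a $\mu_3$-linearization which is trivial on the fibres over $\Sigma$.
Hence large multiples of $h$ and $h'$ are represented by very ample bundles with such linearizations, whose sections take arbitrary values at any three points.

Consider the sections on which $\zeta^\ast$ acts with a given eigenvalue $\chi\in\{\zeta,\overline\zeta\}$.
They vanish on $\Sigma$.
Restriction to a free orbit is surjective and equivariant, so they have no other base points.
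For the same reason, their differentials at a point of $\Sigma$ fill the $\chi$-eigenspace of the cotangent space.
The two eigenspaces have dimensions $g_+=|\eps^{-1}(1)|$ and $g_-=|\eps^{-1}(-1)|$.

Take $g_+$ general sections with eigenvalue $\zeta$ and $g_--3$ general sections with eigenvalue $\overline\zeta$, exactly one of them in the bundle which belongs to $h'$.
Their differentials are linearly independent along $\Sigma$, and Bertini's theorem applies elsewhere.
On the cotangent spaces of $X_0$ along $\Sigma$, only the eigenvalue $\overline\zeta$ remains.
\end{proof}

Let $\hat X$ be the blow-up of $X_0$ in $\Sigma$.
The fixed locus of $\mu_3$ on $\hat X$ is the exceptional divisor, so
\[
X:=\hat X/\mu_3
\]
is a smooth projective threefold.
We call any threefold obtained in this way \emph{admissible of type $\eps$}.
The canonical bundles of $X$ and $X_0$ have the same pullback to $\hat X$, so $K_X$ is nef and big.

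\begin{lemma} \label{lem:sconnected}
An admissible threefold is simply connected.
\end{lemma}

\begin{proof}
Write $A=\C^g/\Gamma$.
By the Lefschetz theorem, $\pi_1(\hat X)=\Gamma$.
Thus $X$ is the quotient of the simply connected manifold $\hat X\times_A\C^g$ by the properly discontinuous action of $\Gamma\rtimes\mu_3$.
By Armstrong's theorem \cite{armstrong}, $\pi_1(X)$ is the quotient of this group by the subgroup generated by the elements which have a fixed point.
An element outside $\Gamma$ fixes a point of $\C^g$.
This point lies over $\Sigma$, and the exceptional plane above it is fixed pointwise.
The elements outside $\Gamma$ generate the group.
\end{proof}

\begin{lemma} \label{lem:conjugate}
If $X$ is admissible of type $\eps$, then $X^\sigma$ is admissible of type $\eps\circ\sigma^{-1}$ or $-\eps\circ\sigma^{-1}$, for the same element $m\in F$.
\end{lemma}

\begin{proof}
The ring $\mathcal O_E$ acts on $A^\sigma$ by base change.
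Its characters on $H^0(A^\sigma,\Omega^1)$ are those on $H^0(A,\Omega^1)$, composed with $\sigma$.
This gives the asserted type, with the sign depending on $\sigma(\zeta)$.

The \'etale isomorphism $H^\ast(A,\Q_\ell)\cong H^\ast(A^\sigma,\Q_\ell)$ respects products and the $E$-action on $H^1$.
It takes divisor classes to the conjugate divisor classes, up to one common factor.
Hence the conjugate of $h$ is an ample class in the subspace $D$ of $H^2(A^\sigma,\Q)$, and the relation $2h'=\partial_mh$ is preserved.
All other steps of the construction are algebraic.
\end{proof}

\subsection{The cohomology algebra}
Let $X$ be admissible of type $\eps$.
By the Lefschetz theorem,
\begin{equation} \label{eq:H2X}
H^2(X,\Q)=T_\eps\oplus D\oplus N_X ,
\end{equation}
where $N_X$ is spanned by the exceptional planes.
The summand $D\oplus N_X$ has type $(1,1)$, and $N_X$ annihilates $T\oplus D$.
We regard a pair $(v,w)$ as an oriented edge of the complete graph on $I$.

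\begin{lemma} \label{lem:mult}
There is a constant $c_X>0$ such that the following holds in $H^\ast(X,\C)$.
\begin{enumerate}
\item A product of three classes $s_{vw}$ is nonzero if and only if the three edges form an oriented triangle. Moreover, $|\int_Xs_{uv}s_{vw}s_{wu}|=c_X\gamma_{uvw}$.
\item We have $s_{vw}s_{ab}=0$ unless $a=w$ or $b=v$.
\item We have $s_{ab}s_{ba}=\eps_a\eps_b\,\theta_a\theta_b$. If $y\in H^2(X,\C)$ has $D$-component $\sum y_u\theta_u$, then $\int_Xy\,\theta_a\theta_b=c_X\Lambda_{ab}\bigl((y_u)_u\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $T\oplus D$, the cubic form of $X$ is a positive multiple of $\int_Axyz\,h'h^{g-4}$.
A monomial of degree six in the $\omega_t$ and $\overline\omega_t$ therefore has nonzero integral exactly when it is a multiple of $\theta_u\theta_v\theta_w$ for distinct $u,v,w$, and
$\int_X\theta_u\theta_v\theta_w=c_X\gamma_{uvw}$.
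This gives (1) and (3).

If $s_{vw}s_{ab}$ pairs nontrivially with $\omega_t\wedge\overline\omega_u$, then $\{v,a,t\}=\{w,b,u\}$ is a set with three elements.
If $a\neq w$ and $b\neq v$, this forces $w=t=b$, which is impossible.
So (2) follows from Poincar\'e duality.
\end{proof}

\section{Marked cohomology algebras} \label{sec:markings}
In this section and the next, we fix an admissible threefold $X$ of type $\eps$.
Let $R\subseteq H^{2\ast}(X,\Q)$ be the subalgebra generated by $T$.
Let $Y$ be any compact K\"ahler manifold, and let $K$ be $\Q$ or $\R$.

For an injective homomorphism of graded algebras $\phi:R\otimes K\to H^{2\ast}(Y,K)$, we put
\[
U=\phi(T\otimes K)\qquad\text{and}\qquad N=\{y\in H^2(Y,K)\mid yU=0\} ,
\]
and we write $s_{vw}$ for $\phi(s_{vw})$.
By Lemma \ref{lem:mult}(1), no nonzero element of $U$ annihilates $U\cdot U$.
In particular, $U\cap N=0$.

\begin{definition}
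We call $\phi$ an \emph{$X$-marking} of $Y$ over $K$ if the following holds for all $v\neq w$.
\begin{enumerate}
\item[(M)] If $y\in H^2(Y,\C)$ satisfies $y\,s_{ab}s_{ba}=0$ for all $\{a,b\}$ compatible with $\{v,w\}$, then $y\in (U\oplus N)_\C$.
\end{enumerate}
\end{definition}

The existence of an $X$-marking depends only on the graded algebra $H^{2\ast}(Y,K)$.
By (A1) and Lemma \ref{lem:mult}(3), the inclusion of $R$ is an $X$-marking of $X$ itself.

For the rest of this section we fix an $X$-marking of $Y$ over $K$, and put
\[
N_0=\{n\in N\mid nN=0\}\qquad\text{and}\qquad P=U\oplus N_0 .
\]
Since $N_0P=0$, a product of two or more elements of $P$ depends only on their images in $P/N_0\cong T\otimes K$.

\subsection{Derivations}

\begin{proposition} \label{prop:der}
Every derivation $\delta$ of $H^{2\ast}(Y,\C)$ preserves $P_\C$ and $(N_0)_\C$.
On the quotient, each $s_{vw}$ is an eigenvector of $\delta$.
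If the eigenvalues $\lambda_{vw}$ satisfy $\lambda_{wv}=-\lambda_{vw}$ for all $v\neq w$, then $\lambda_{vw}=\lambda_v-\lambda_w$ for suitable numbers $\lambda_v$.
\end{proposition}

\begin{proof}
We extend all scalars to $\C$.
Let $\{a,b\}$ be disjoint from $\{v,w\}$.
Then $s_{vw}s_{ab}=s_{vw}s_{ba}=0$ by Lemma \ref{lem:mult}(2).
Applying $\delta$ to the first relation and multiplying by $s_{ba}$, we get $\delta(s_{vw})s_{ab}s_{ba}=0$.
The same equation holds for $\{a,b\}=\{v,w\}$, because $s_{vw}^2=0$.
By (M), we can therefore write
\[
\delta|_U=\alpha+\beta\qquad\text{with}\qquad\alpha:U\to U,\quad\beta:U\to N .
\]

Condition (M) also shows that the annihilator of $U\cdot U$ in $H^2$ lies in $U\oplus N$, and hence equals $N$.
For $n\in N$ and $x,x'\in U$, we have $0=\delta(nxx')=\delta(n)xx'$.
Thus $\delta$ preserves $N$, and consequently $N_0$.
Moreover,
\[
0=\delta(nx)=\delta(n)x+n\,\alpha(x)+n\,\beta(x)=n\,\beta(x) .
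\]
So $\beta$ takes values in $N_0$, and $\delta$ preserves $P$.

Next we show that the coefficient of $s_{ab}$ in $\alpha(s_{vw})$ vanishes if $(a,b)\neq(v,w)$.
By Lemma \ref{lem:mult}(1), it suffices to find $u\neq a,b$ with $\alpha(s_{vw})s_{bu}s_{ua}=0$.

If $a\neq v$ and $b\neq w$, we take $u\notin\{v,w,a,b\}$.
Then $s_{vw}s_{bu}=s_{vw}s_{ua}=0$.
We apply $\delta$ to the first relation and multiply by $s_{ua}$.

If $b=w$, we take $u=v$.
We apply $\delta$ to $s_{vw}s_{va}=0$ and multiply by $s_{wv}$.
This gives the desired equation, because $s_{vw}s_{wv}$ annihilates $P$.

If $a=v$, we take $u=w$ and argue in the same way with $s_{vw}s_{bw}=0$.

Finally, the products $s_{uv}s_{vw}s_{wu}$ are nonzero and proportional to each other, and $\delta$ multiplies such a product by $\lambda_{uv}+\lambda_{vw}+\lambda_{wu}$.
This sum is therefore the same for all oriented triangles.
If $\lambda$ is antisymmetric, then reversing a triangle shows that the sum is zero.
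This proves the last assertion.
\end{proof}

\subsection{Hodge types}

\begin{proposition} \label{prop:type}
The subspaces $N_0\subseteq P$ are sub-Hodge structures of $H^2(Y,K)$, and $N_0$ has type $(1,1)$.
The marking identifies $P/N_0$ with $T_{\eps'}\otimes K$, where $\eps'$ is a sign function which differs from one of $\pm\eps$ in at most one element of $I$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:der}, applied to $\delta_Y$, both subspaces are sub-Hodge structures.
Since $N_0\cdot N_0=0$, Lemma \ref{lem:signs} shows that $N_0$ has type $(1,1)$.

The eigenvalues $\lambda_{vw}$ of $\delta_Y$ lie in $\{0,\pm1\}$.
They are antisymmetric, because $\overline s_{vw}=-s_{wv}$.
Hence $\lambda_{vw}=\lambda_v-\lambda_w$, where the $\lambda_v$ take either one value or two values at distance one.
So $\lambda_{vw}=(\eps'_v-\eps'_w)/2$ for some sign function $\eps'$.

Choose classes
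\begin{equation} \label{eq:lift}
\tilde s_{ab}\in s_{ab}+(N_0)_\C
\end{equation}
of pure Hodge type.
Each of them has square zero and is linearly independent from its complex conjugate.
By Lemma \ref{lem:signs}, the number $\ell(s_{ab}\overline s_{ab})$ has the sign $-\eps'_a\eps'_b$.

On the other hand, by Poincar\'e duality on $X$, the real linear form $\ell\circ\phi$ on $R^4\otimes\R$ is given by cup product with some class in $H^2(X,\R)$.
By Lemma \ref{lem:mult}(3), there is thus a vector $y\in\R^I$ with
\[
\ell(s_{ab}\overline s_{ab})=-\eps_a\eps_b\,c_X\Lambda_{ab}(y)
\]
for all $a\neq b$.
We conclude by applying (A2) to $\eta=\eps\eps'$.
\end{proof}

In particular, every block $B$ satisfies
\begin{equation} \label{eq:k}
|k_B(\eps')-k_B(\eps)|\leq1 ,
\end{equation}
and the difference is nonzero for at most one block.
Hence $k_B(\eps')\geq3$, and Lemma \ref{lem:T} applies to $\eps'$.

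\section{Bimeromorphic invariance of markings} \label{sec:birational}
In this section all markings are over $\Q$.
Given an $X$-marking of $Y$, let $P_0\subseteq P$ be the smallest rational sub-Hodge structure whose complexification contains $P^{2,0}$.
We call the marking \emph{normalized} if $U\subseteq P_0$.

\begin{lemma} \label{lem:normalize}
If $Y$ has an $X$-marking, then it has a normalized one.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:T}(2), $P_0$ surjects onto $P/N_0$.
So there is a linear map $\nu:T\to N_0$ such that $U'=(\phi+\nu)(T)$ lies in $P_0$.
We replace $\phi$ by $\phi+\nu$ in degree two and leave it unchanged in the other degrees.
Since $N_0P=0$, the result is again an injective algebra homomorphism.
The annihilator of $U'$ contains $N$, and it equals $N$ because $U'\cdot U'=U\cdot U$.
Hence $N$, $N_0$, $P$ and $U\oplus N$ are unchanged, and (M) still holds.
\end{proof}

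\begin{lemma} \label{lem:vanishing}
Let $Y$ carry a normalized $X$-marking, and let $r:H^2(Y,\Q)\to W$ be a morphism of Hodge structures.
Then $r(U)=0$ in each of the following cases.
\begin{enumerate}
\item The rank of $r$ is less than $d$.
\item There are $v,w\in I$ such that $r$ kills all classes $\tilde s_{ab}$ from (\ref{eq:lift}) which have type $(2,0)$ and satisfy $a,b\notin\{v,w\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P'=P\cap\ker r$.
In both cases, $P'$ surjects onto $P/N_0$ by Lemma \ref{lem:T}(2).
So $P/P'$ is a quotient of $N_0$ and has type $(1,1)$.
Therefore $P^{2,0}\subseteq P'_\C$, which gives $U\subseteq P_0\subseteq P'$.
\end{proof}

The following is the key result of this paper.

\begin{proposition} \label{prop:invariance}
If $Y_1$ and $Y_2$ are stably bimeromorphic compact K\"ahler manifolds and $Y_1$ has an $X$-marking, then so does $Y_2$.
Consequently, every compact K\"ahler manifold which is linked to $X$ has an $X$-marking.
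\end{proposition}

\begin{proof}
We treat products, blow-ups and descent separately.

\textbf{Step 1:} If $b_1(Y)=0$ or $b_1(Z)=0$, then a marking of $Y$ pulls back to a marking of $Y\times Z$.

Here $H^2(Y\times Z)=H^2(Y)\oplus H^2(Z)$.
Since $s_{ab}s_{ba}\neq0$, the K\"unneth formula shows that $(y+z)s_{ab}s_{ba}=0$ implies $z=0$.
So (M) for $Y\times Z$ follows from (M) for $Y$.

\textbf{Step 2:} A normalized marking of $Y$ pulls back to a marking of the blow-up $Y'$ of $Y$ along any submanifold $C$.

We may assume that $C$ has codimension $\geq2$.
Suppose that $(y+ce)s_{ab}s_{ba}=0$ for all $\{a,b\}$ compatible with $\{v,w\}$.
By Lemma \ref{lem:blow-up} and (M), we have $y\in(U\oplus N)_\C$.
This settles the case $c=0$.
If $c\neq0$, then Lemma \ref{lem:blow-up} shows that
\[
\tilde s_{ab}\cdot\overline{\tilde s_{ab}}=-s_{ab}s_{ba}
\]
restricts to zero on $C$ for all $a,b\notin\{v,w\}$.
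If $\tilde s_{ab}$ has type $(2,0)$, it follows that $\tilde s_{ab}|_C=0$.
This is clear if $\dim C\leq1$, and it follows from Lemma \ref{lem:signs} otherwise.
By Lemma \ref{lem:vanishing}(2), all of $U$ restricts to zero on $C$.
Thus $e$ annihilates $U$, which proves (M) on $Y'$.

\textbf{Step 3:} Let $Y'\to Y$ be a surjective holomorphic map of compact K\"ahler manifolds. A marking of $Y'$ with $U\subseteq H^2(Y,\Q)$ is a marking of $Y$.

The pullback map is injective, see \cite[Lemma 7.28]{voisin1}, so $\phi$ factors through $H^{2\ast}(Y,\Q)$.
If $y\in H^2(Y,\C)$ satisfies the hypothesis of (M), then $y=x+n$ on $Y'$ with $x\in U_\C$ and $nU=0$.
The class $n=y-x$ comes from $Y$, and so (M) holds on $Y$.

Now let $Y_1\times\CP^a$ be bimeromorphic to $Y_2\times\CP^b$.
By Hironaka's elimination of indeterminacies, see \cite{hironaka} and \cite[Section 1.2]{akmw}, there is a finite sequence of blow-ups with smooth centres $Y'\to Y_1\times\CP^a$ such that the induced map $Y'\to Y_2\times\CP^b$ is holomorphic.
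By Steps 1 and 2 and Lemma \ref{lem:normalize}, $Y'$ has a normalized marking.
The quotient $H^2(Y',\Q)/H^2(Y_2,\Q)$ has type $(1,1)$, because $h^{2,0}(Y')=h^{2,0}(Y_2)$.
So $U\subseteq H^2(Y_2,\Q)$ by Lemma \ref{lem:vanishing}(2), and Step 3 applies.
\end{proof}

\begin{corollary} \label{cor:model}
Let $Y$ be a smooth projective variety which is stably birational to $X$.
Then $Y$ has an $X$-marking which embeds $T_\eps$ as a sub-Hodge structure $U$ of $H^2(Y,\Q)$, and $U$ has a rational complement of type $(1,1)$.
\end{corollary}

\begin{proof}
A marking which is a morphism of Hodge structures on $T_\eps$ is normalized, by Lemma \ref{lem:T}(2).
Starting from the inclusion of $R$, the above proof therefore uses only pullback and descent, and both preserve this property.
The complement exists because $H^2(Y,\Q)$ is polarizable and $h^{2,0}(Y)=h^{2,0}(X)=\dim T_\eps^{2,0}$.
\end{proof}

\section{Conjugate varieties which are not linked} \label{sec:main}
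Theorem \ref{thm:main} and Corollary \ref{cor:pi1} will follow from a more precise statement.

\begin{theorem} \label{thm:main'}
Let $X_1$ and $X_2$ be admissible threefolds of types $\eps_1$ and $\eps_2$.
Let $Z_1$ and $Z_2$ be compact K\"ahler manifolds, possibly points, with $b_2(Z_2)<d$.
If $X_1\times Z_1$ and $X_2\times Z_2$ are linked, then
\begin{equation} \label{eq:close}
|k_B(\eps_1)-k_B(\eps_2)|\leq1\qquad\text{for all blocks $B$.}
\end{equation}
\end{theorem}

\begin{proof}
By Step 1 in the proof of Proposition \ref{prop:invariance}, $X_1\times Z_1$ has an $X_1$-marking.
By that proposition and Lemma \ref{lem:normalize}, $X_2\times Z_2$ has a normalized $X_1$-marking.
Lemma \ref{lem:vanishing}(1) shows that the projection to $H^2(Z_2,\Q)$ kills $U$.
By Step 3, we obtain an $X_1$-marking of $X_2$.
So Proposition \ref{prop:type} exhibits a Hodge structure $T_{\eps'}$ as a rational subquotient of $H^2(X_2,\Q)$, where
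\[
|k_B(\eps')-k_B(\eps_1)|\leq1 .
\]

Let $a\neq b$ lie in the same block and satisfy $\eps_2(a)=\eps_2(b)$.
By Lemma \ref{lem:field}, some $\rho\in\Aut(\C)$ fixes $\zeta$ and acts on $I$ as the transposition of $a$ and $b$.
By (\ref{eq:H2X}), its action on coefficients preserves $H^{1,1}(X_2)$.
It therefore preserves $T_{\eps'}^{1,1}$.
For a third element $u\in I$, this says that $\eps'_a=\eps'_u$ if and only if $\eps'_b=\eps'_u$.
Hence $\eps'_a=\eps'_b$.

Since $\eps'$ is non-constant on each block, it follows that on each block it agrees with $\eps_2$ or with $-\eps_2$.
Thus $k_B(\eps')=k_B(\eps_2)$, which proves the theorem.
\end{proof}

We now specify the threefold of the introduction.
By (\ref{eq:d}), there is a sign function $\eps$ for which the numbers $k_B(\eps)$ are
\begin{equation} \label{eq:choice}
4,\ 6,\ \ldots,\ 2[L:\Q]+2
\end{equation}
in some order.
From now on, $X$ denotes an admissible threefold of this type.
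By Lemmas \ref{lem:sconnected} and \ref{lem:conjugate}, all its conjugates are simply connected.

\begin{lemma} \label{lem:blocks}
If the types of $X^\sigma$ and $X^\tau$ from Lemma \ref{lem:conjugate} satisfy (\ref{eq:close}), then $\sigma|_L=\tau|_L$.
\end{lemma}

\begin{proof}
The condition reads $|k_{\sigma^{-1}B}(\eps)-k_{\tau^{-1}B}(\eps)|\leq1$.
By (\ref{eq:choice}), it implies $\sigma^{-1}B=\tau^{-1}B$ for all $B$.
So $\sigma$ and $\tau$ induce the same permutation of $\Hom(L,\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:main'}, where $Z_1$ and $Z_2$ are points, with Lemma \ref{lem:blocks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
By Propositions \ref{prop:invariance} and \ref{prop:type}, $H^2(Y,\Q)$ has a subquotient $T_{\eps'}$.
The numbers $k_B(\eps')$ are pairwise distinct, since they arise from (\ref{eq:choice}) by changing at most one entry by one.
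Let $\rho\in\Aut(\C)$ fix $K$.
Then $\rho$ preserves $H^{1,1}(Y)$, and hence $T_{\eps'}^{1,1}$.
This means that $\eps'\circ\rho=\pm\eps'$.
So $k_{\rho B}(\eps')=k_B(\eps')$ for all $B$, and $\rho$ fixes $L$.
Since $K$ is the fixed field of $\Aut(\C/K)$, we get $L\subseteq K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pi1}]
The variety $Z$ is defined over a finitely generated field $K_0\subseteq\C$.
Choose a prime $p$ with $\sqrt p\notin K_0$, and $\sigma\in\Aut(\C/K_0)$ with $\sigma(\sqrt p)=-\sqrt p$.
We construct $X$ for $L=\Q(\sqrt p)$ and some $d>b_2(Z)$.
Then $X\times Z$ and its conjugate $X^\sigma\times Z$ have fundamental group $\pi_1(Z)$.
They are not linked, by Theorem \ref{thm:main'} and Lemma \ref{lem:blocks}.
\end{proof}

\section{Proof of Theorem \ref{thm:real}} \label{sec:real}
Put $X_1=X^\sigma$ and $X_2=X^\tau$, with types $\eps_1$ and $\eps_2$.
Suppose that $Y_1$ and $Y_2$ are stably birational to $X_1$ and $X_2$ and have isomorphic even-degree real cohomology algebras.
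By Lemma \ref{lem:blocks}, it suffices to prove (\ref{eq:close}).
The isomorphism need not respect the rational structures, and this is where we use (A3).

By Corollary \ref{cor:model}, $H^2(Y_1,\Q)$ is the sum of $T_{\eps_1}$ and a Hodge structure of type $(1,1)$, and the first summand comes from an $X_1$-marking.
We denote its basis by $s_{vw}$.
The same corollary gives an $X_2$-marking of $Y_2$, which we transport to an $X_2$-marking of $Y_1$ over $\R$.
We denote its basis by $t_{vw}$.
The symbols $P$, $N_0$ and $\eps'$ refer to this second marking.

Let $\mathfrak m=\mathfrak m_{\eps_1}$ act on $T_{\eps_1}\otimes\C$ as in Section \ref{subsec:T}, and by zero on the complement.
Each element of $\mathfrak m$ then acts on $H^2(Y_1,\C)$ as a real linear combination of the derivations $\rho^{-1}\delta_{Y_1}\rho$.
The action is diagonal with real eigenvalues, and it anticommutes with complex conjugation.
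By Lemma \ref{lem:T}(1), the eigenspaces with nonzero character are exactly the lines $\C s_{ab}$.

By Proposition \ref{prop:der}, $\mathfrak m$ acts on $(P/N_0)_\C$, and $t_{vw}$ is an eigenvector with character $\chi_v-\chi_w$ for suitable linear forms $\chi_v$ on $\mathfrak m$.
These forms are not all equal, because $\eps'$ is non-constant by (\ref{eq:k}).
If $\chi_v=\chi_{v'}$ for some $v\neq v'$, we choose $w$ with $\chi_w\neq\chi_v$.
Then $t_{vw}$ and $t_{v'w}$ have the same nonzero character, which is impossible.
So all $t_{vw}$ have nonzero character.

Lifting them to eigenvectors in $P_\C$, we obtain a permutation $(v,w)\mapsto(a,b)$ of the oriented edges and constants $c_{vw}\neq0$ with
\begin{equation} \label{eq:ts}
t_{vw}\equiv c_{vw}\,s_{ab}\mod (N_0)_\C .
\end{equation}
Complex conjugation shows that this permutation commutes with reversal of edges, and that $|c_{vw}|=|c_{wv}|$.
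By Lemma \ref{lem:mult}(1), the induced permutation of the unoriented edges takes triangles to triangles, and hence adjacent edges to adjacent edges.
The only sets of $g-1$ pairwise adjacent edges are the sets of edges through a vertex.
So the permutation of the unoriented edges is induced by a permutation $\pi$ of $I$.

We now multiply (\ref{eq:ts}) around a triangle and take absolute values.
By Lemma \ref{lem:mult}(1), there is a constant $c>0$ with
\[
\gamma_{uvw}=c^3\,|c_{uv}|\,|c_{vw}|\,|c_{wu}|\,\gamma_{\pi u,\pi v,\pi w}
\]
for all distinct $u,v,w$.
Here the numbers $\gamma$ are the same for $X_1$ and $X_2$, by Lemma \ref{lem:conjugate}.
Property (A3) gives $\pi=\id$.

By (\ref{eq:ts}), the class $t_{vw}\in(P/N_0)_\C$ therefore has type $(1,1)$ if and only if $s_{vw}$ does.
Hence $\eps'=\pm\eps_1$.
Now (\ref{eq:close}) follows from (\ref{eq:k}), applied to the $X_2$-marking.
This proves Theorem \ref{thm:real}. \qed

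\begin{remark}
Rational coefficients enter Theorem \ref{thm:main} through Lemma \ref{lem:T}(2): a rational sub-Hodge structure which contains the $(2,0)$-classes of $T_{\eps'}$ contains its $(1,1)$-classes as well.
This fails over $\R$.
We do not know whether Theorem \ref{thm:main} remains true if isomorphisms of real cohomology algebras are allowed in the chains.
\end{remark}

\begin{remark}
Our results do not settle the conjugation invariance of the algebra of rational Hodge classes \cite[Conjecture 2]{schreieder}, and they are consistent with it.
Indeed, the algebra $R$ is generated by transcendental classes, and our threefolds satisfy the Hodge conjecture.
\end{remark}

\end{document}
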